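\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\U}{\mathcal{U}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Fb}{\mathbb{F}}
\newcommand{\Mcb}{M_{cb}A}

\begin{document}

\title[Multipliers which are not completely bounded]
{Every non-amenable discrete group has a Fourier multiplier which is not completely bounded}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a discrete group, and let $A(G)$ be its Fourier algebra. We prove that all multipliers of $A(G)$ are completely bounded if and only if $G$ is amenable. This extends a 1981 theorem of Bo\.zejko from groups containing a non-abelian free group to all non-amenable groups, and it answers a question stated by He, Todorov and Turowska. The multiplier we obtain is non-negative, acts as a compact operator, and maps $A(G)$ into $\ell^2(G)$. Littlewood multipliers reduce the problem to an inequality for positive functions, which we disprove by means of the Green function of a random walk near its radius of convergence. Free Burnside groups of large odd exponent are among the groups covered.
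\end{abstract}

\maketitle

\section{Introduction}

Our starting point is a theorem of Bo\.zejko, according to which the Fourier algebra of a non-abelian free group has a multiplier that is not completely bounded \cite{Bo1}. Recall that the Fourier algebra $A(G)$ of a discrete group $G$ consists of the coefficients of the left regular representation, and that a function $\psi$ is a {\it multiplier} if $\psi A(G)\subseteq A(G)$. We write $MA(G)$ for the space of multipliers and $\Mcb(G)$ for the space of completely bounded ones, which are the same as the Herz--Schur multipliers \cite{BF}. If $B(G)$ denotes the space of coefficients of all unitary representations, then
$$B(G)\subseteq \Mcb(G)\subseteq MA(G),$$
and the three spaces coincide when $G$ is amenable (see \cite{DH}).

Two of the three possible equalities have long been known to characterize amenability. For $B(G)=MA(G)$ this is due to Nebbia \cite{Ne}, and to Losert \cite{Lo1} for locally compact groups. For $B(G)=\Mcb(G)$ it is due to Bo\.zejko \cite{Bo2}. The third equality,
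\begin{equation}\label{eq-problem}
\Mcb(G)=MA(G),
\end{equation}
fails for discrete groups containing the free group $\Fb_2$ by \cite{Bo1}; further examples on free groups appear in \cite{HSS} and \cite{BFZ}. On the other hand, Losert proved that \eqref{eq-problem} holds for the non-amenable Lie group $SL(2,\mathbb{R})$ \cite{Lo2}. Whether it can hold for a non-amenable discrete group is posed as an open question by He, Todorov and Turowska \cite[Section 6]{HTT}. The recent solution of Dixmier's problem announced in \cite{OA} does not decide this question, since coefficients of uniformly bounded representations always belong to $\Mcb(G)$.

We show that {\it a discrete group satisfies \eqref{eq-problem} if and only if it is amenable} (Theorem \ref{T:main}).

Our approach was suggested by the work of Lee, Samei and Spronk on weighted group algebras \cite{LSS}. They prove that certain algebras $\ell^1(G,\omega)$ are isomorphic to operator algebras by showing that a positive kernel built from the weight is a Littlewood multiplier, so that it remains a Schur multiplier after multiplication by any bounded function. For polynomial weights on $\Fb_2$ they show that a suitable choice of signs destroys the Schur bound. In both directions, a question about operator norms is decided by the size of a positive function. We treat \eqref{eq-problem} in the same way. By a theorem of Pisier \cite{Pi}, it is enough to find a function which multiplies $A(G)$ into $\ell^2(G)$ but is not a Littlewood function.

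The difficulty is that a general non-amenable group offers no free subsets and no Haagerup inequality. We therefore replace the weights defined by word length with the Green function $g_r$ of a random walk, and we argue by a dichotomy. As $r$ approaches the radius of convergence, the Littlewood norm of $g_r^{1/2}$ always tends to infinity. If it outgrows the norm of $g_r^{1/2}$ as a multiplier from $A(G)$ to $\ell^2(G)$, we are done. If it does not, then $g_r$ has large mass on a set which behaves like an amenable subgroup. A count of paths shows that random translates of this set give almost orthogonal convolution operators, and these can take the place of free generators in the construction of a two-parameter lacunary set.

Two-parameter lacunary sets are the classical source of examples on free groups (\cite{Bo1}, \cite{BFZ}). Our level set estimate is of the kind used in Cheeger inequalities and by Bilu and Linial \cite{BL}. Relations between Littlewood norms, amenability and spectral radii were studied earlier in \cite{Wy} and \cite{GGMT}.

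Sections \ref{S:mult} and \ref{S:Littlewood} introduce two quantities $Q(\nu)$ and $N(\nu)$ which control bounded and completely bounded multipliers, respectively, and Section \ref{S:Green} collects what we need about Green functions. In Section \ref{S:level} we estimate $N(g_r)$, and in Section \ref{S:orth} we obtain the almost orthogonality. The main theorem is proved in Section \ref{S:main}. Section \ref{S:remarks} gives some consequences, and Section \ref{S:examples} is devoted to examples.

\section{Preliminaries}

Throughout, $G$ denotes a discrete group. For functions $\nu,v:G\to[0,\infty)$ and a set $E\subseteq G$, we write
$$\la\nu,v\ra=\sum_{s\in G}\nu(s)v(s)\quad\text{and}\quad \nu(E)=\sum_{s\in E}\nu(s),$$
allowing the value $\infty$. We call $\nu$ {\it symmetric} if $\nu(s^{-1})=\nu(s)$ for all $s$.

\subsection{Multipliers of the Fourier algebra}\label{S:mult}

Let $\lambda$ be the left regular representation on $\ell^2(G)$, and put
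$$u_{\xi,\eta}(s)=\la\lambda(s)\xi,\eta\ra,\qquad u_\xi=u_{\xi,\xi}\qquad(\xi,\eta\in\ell^2(G)).$$
The norm of $u\in A(G)$ is the infimum of $\norm{\xi}_2\norm{\eta}_2$ over all ways of writing $u=u_{\xi,\eta}$. Taking $\xi$ to be the point mass at the identity, we see that $\ell^2(G)\subseteq A(G)$ contractively.

A function $\psi$ belongs to $MA(G)$ exactly when $\lambda(s)\mapsto\psi(s)\lambda(s)$ extends to a bounded map on $C^*_r(G)$, and the norm of this map equals the multiplier norm $\norm{\psi}_M$ \cite{DH}. Its completely bounded norm is denoted by $\norm{\psi}_{cb}$, and $\Mcb(G)$ is the Banach space of functions for which this is finite. Since the completely bounded norm can be tested on finite sums $\sum a_s\otimes\lambda(s)$, closed balls of $\Mcb(G)$ are closed under pointwise limits.

We will mostly work with the set
$$\U=\{u_{\xi,\eta}:\ \xi,\eta\ge0,\ \norm{\xi}_2=\norm{\eta}_2=1\}.$$
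Its elements take values in $[0,1]$, and it is invariant under left and right translations. Since $|u_{\xi,\eta}|\le u_{|\xi|,|\eta|}$, we have
\begin{equation}\label{eq-norm}
\norm{\lambda(f)}=\sup_{u\in\U}\la f,u\ra\qquad(0\le f\in\ell^1(G)).
\end{equation}
In particular, $0\le f\le f'$ implies $\norm{\lambda(f)}\le\norm{\lambda(f')}$. For $\nu:G\to[0,\infty)$ we define
$$Q(\nu)=\sup_{u\in\U}\la\nu,u^2\ra .$$

\begin{lem}\label{L:Q}
A function $\psi:G\to\C$ satisfies $\psi A(G)\subseteq\ell^2(G)$ if and only if $Q(|\psi|^2)<\infty$. In this case $\psi\in MA(G)$ and $\norm{\psi}_M\le Q(|\psi|^2)^{1/2}$.
\end{lem}

\begin{proof}
The inequality $|u_{\xi,\eta}|\le u_{|\xi|,|\eta|}$ shows that $Q(|\psi|^2)^{1/2}$ is the supremum of $\norm{\psi u}_2$ over the unit ball of $A(G)$. The first claim now follows from the closed graph theorem, and the second from $\norm{\psi u}_{A(G)}\le\norm{\psi u}_2$.
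\end{proof}

\subsection{Littlewood functions}\label{S:Littlewood}

We say that $\varphi:G\to\C$ is a {\it Littlewood function} if we can write $\varphi(st)=f_1(s,t)+f_2(s,t)$ with
$$\sup_t\sum_s|f_1(s,t)|^2<\infty\quad\text{and}\quad\sup_s\sum_t|f_2(s,t)|^2<\infty .$$
In the terminology of \cite{LSS}, this says that the kernel $\varphi(st)$ is a Littlewood multiplier. For $\nu:G\to[0,\infty)$ we define
$$N(\nu)=\sup_F\frac1{|F|}\sum_{x,y\in F}\nu(xy^{-1}),$$
where $F$ runs over the non-empty finite subsets of $G$.

\begin{thm}[Pisier, {\cite[Theorems 0.1 and 0.2]{Pi}}]\label{T:Pisier}
For $\varphi:G\to\C$, the following are equivalent:
\begin{enumerate}
\item[(i)] $\eps\varphi\in\Mcb(G)$ for every bounded function $\eps:G\to\C$;
\item[(ii)] $\eps\varphi\in\Mcb(G)$ for almost every choice of signs $\eps\in\{-1,1\}^G$;
\item[(iii)] $\varphi$ is a Littlewood function;
\item[(iv)] $N(|\varphi|^2)<\infty$.
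\end{enumerate}
\end{thm}

The equivalence of (iii) and (iv) goes back to Varopoulos \cite{Va}. In \cite{Pi}, condition (iv) is written as $\sum_{(s,t)\in E\times E'}|\varphi(st)|^2\le C|E|$ for all finite sets with $|E|=|E'|$. Taking $E'=E^{-1}$ gives our form, and taking $F=E\cup E'^{-1}$ gives the converse.

Both $Q$ and $N$ are monotone, positively homogeneous and countably subadditive. Moreover, $N(\nu)$ is the supremum of $N(\nu1_F)$ over the finite sets $F$.

\subsection{Green functions on non-amenable groups}\label{S:Green}

Suppose that $G$ is not amenable. Then some finitely generated subgroup is not amenable, so Kesten's theorem \cite{Ke} gives a finitely supported symmetric probability measure $\sigma$ on $G$ with $\norm{\lambda(\sigma)}<1$. We fix $\sigma$ and put
$$\mu=\sigma*\sigma,\qquad S=\operatorname{supp}\mu,\qquad \kappa=\min_{s\in S}\mu(s),\qquad\rho=\norm{\lambda(\mu)}\in(0,1).$$
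For $1<r<1/\rho$, the {\it Green function} is
$$g_r=\sum_{k=0}^\infty r^k\mu^{*k}.$$
See \cite{Wo} for background. Since $\lambda(\mu)=\lambda(\sigma)^2\ge0$, each $\mu^{*k}$ is symmetric and positive definite, and hence so is $g_r$. Directly from the definition,
\begin{equation}\label{eq-super}
\mu^{*\ell}*g_r\le r^{-\ell}g_r\qquad(\ell\ge1).
\end{equation}
It is essential for us that $r>1$, so that the factor $r^{-\ell}$ can be made small.

By \eqref{eq-norm} we have $\la\mu^{*k},u^2\ra\le\la\mu^{*k},u\ra\le\rho^k$ for $u\in\U$. Therefore
\begin{equation}\label{eq-finite}
1\le Q(g_r)\le(1-r\rho)^{-1}<\infty .
\end{equation}
Finally, the operator $P_k=(\lambda\otimes\lambda)(\sigma)^{2k}$ is positive, and
$$\la\mu^{*k},u_{\xi,\eta}^2\ra=\la P_k(\xi\otimes\xi),\eta\otimes\eta\ra\le\tfrac12\la\mu^{*k},u_\xi^2\ra+\tfrac12\la\mu^{*k},u_\eta^2\ra$$
for $\xi,\eta\ge0$. Multiplying by $r^k$ and summing, we get
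\begin{equation}\label{eq-diag}
Q(g_r)=\sup\{\la g_r,u_\xi^2\ra:\ \xi\ge0,\ \norm{\xi}_2=1\}.
\end{equation}

\section{Multipliers which are not completely bounded}

Our aim is to show that $N/Q$ is unbounded on every non-amenable group. In Sections \ref{S:level} and \ref{S:orth}, the group $G$ is non-amenable and the notation of Section \ref{S:Green} is in force.

\subsection{Level sets and the size of the Green function}\label{S:level}

For a unit vector $\xi\ge0$ in $\ell^2(G)$, let
$$\theta_\xi(s)=\sum_{x\in G}\min\{\xi(s^{-1}x),\xi(x)\}^2\qquad(s\in G).$$
We write $a_+=\max\{a,0\}$.

\begin{lem}\label{L:level}
Let $\nu:G\to[0,\infty)$, and let $\xi\ge0$ be a unit vector.
\begin{enumerate}
\item[(i)] We have $\frac12\la\nu,u_\xi^2\ra\le\la\nu,\theta_\xi\ra\le N(\nu)$.
\item[(ii)] If $\nu$ is also positive definite, then
$$\la\nu,(u_\xi-t)_+\ra\le\log(1/t)\,\la\nu,\theta_\xi\ra\qquad(0<t<1).$$
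\end{enumerate}
\end{lem}

\begin{proof}
For $p>0$, consider the finite set $F_p=\{x:\xi(x)>p\}$. We have $\int_0^\infty2p|F_p|\,dp=1$, and
$$u_\xi(s)=\int_0^\infty\!\!\int_0^\infty|sF_p\cap F_q|\,dp\,dq,\qquad
\theta_\xi(s)=\int_0^\infty2p\,|sF_p\cap F_p|\,dp .$$
Put
$$b(p,q)=\sum_{s\in G}\nu(s)|sF_p\cap F_q|=\sum_{x\in F_q,\ y\in F_p}\nu(xy^{-1}).$$

(i) Since $b(p,p)\le N(\nu)|F_p|$, we get
$$\la\nu,\theta_\xi\ra=\int_0^\infty2p\,b(p,p)\,dp\le N(\nu).$$
Writing each product $\xi(s^{-1}x)\xi(x)$ as the minimum times the maximum, and using the Cauchy--Schwarz inequality, we also get
$$u_\xi(s)^2\le\theta_\xi(s)\sum_x\big(\xi(s^{-1}x)^2+\xi(x)^2\big)=2\theta_\xi(s).$$

(ii) In the double integral for $u_\xi(s)$, the region $q<tp$ contributes at most $\int_0^\infty tp|F_p|\,dp=t/2$. The same is true of the region $p<tq$. Hence, with $D=\{(p,q):tp\le q\le p/t\}$,
$$(u_\xi(s)-t)_+\le\iint_D|sF_p\cap F_q|\,dp\,dq .$$
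As $\nu$ is positive definite,
$$b(p,q)\le b(p,p)^{1/2}\,b(q,q)^{1/2}\le\frac12\Big(\frac pq\,b(p,p)+\frac qp\,b(q,q)\Big).$$
The region $D$ is symmetric in $p$ and $q$, and so
\begin{align*}
\la\nu,(u_\xi-t)_+\ra&\le\iint_Db(p,q)\,dp\,dq\\
&\le\int_0^\infty p\,b(p,p)\int_{tp}^{p/t}\frac{dq}q\,dp=\log(1/t)\,\la\nu,\theta_\xi\ra .\qedhere
\end{align*}
\end{proof}

The first application is that $N(g_r)$ always blows up.

\begin{prop}\label{P:blowup}
For $1<r<1/\rho$, we have
$$N(g_r)\ge\frac{1}{4\log(4/\rho)}\,\log\frac1{1-r\rho}.$$
In particular, $N(g_r)\to\infty$ as $r\to1/\rho$.
\end{prop}

\begin{proof}
Fix an integer $K\ge1$. The operator $\lambda(\mu)$ is positive and has norm $\rho$, so there is a unit vector $\xi$ with $\la\lambda(\mu)\xi,\xi\ra\ge2^{-1/K}\rho$. Replacing $\xi$ by $|\xi|$, we may assume that $\xi\ge0$. Jensen's inequality for the spectral measure of $\xi$ gives
$$\la\mu^{*k},u_\xi\ra=\la\lambda(\mu)^k\xi,\xi\ra\ge\rho^k/2\qquad(1\le k\le K).$$
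We apply Lemma \ref{L:level}(ii) to the probability measure $\mu^{*k}$ with $t=\rho^k/4$. Since $\log(1/t)\le k\log(4/\rho)$, we obtain
$$\rho^k/4\le\la\mu^{*k},(u_\xi-t)_+\ra\le k\log(4/\rho)\,\la\mu^{*k},\theta_\xi\ra\qquad(1\le k\le K).$$
By Lemma \ref{L:level}(i),
$$N(g_r)\ge\la g_r,\theta_\xi\ra\ge\frac1{4\log(4/\rho)}\sum_{k=1}^K\frac{(r\rho)^k}k .$$
It remains to let $K\to\infty$.
\end{proof}

The second application shows that if $Q(g_r)$ keeps up with $N(g_r)$, then $g_r$ has large mass on a set where some $u_\xi$ is bounded away from zero.

\begin{prop}\label{P:set}
Let $C>0$, and let $\delta\in(0,1)$ satisfy
\begin{equation}\label{eq-delta}
8C\delta\big(1+\log(1/\delta)\big)\le1 .
\end{equation}
Suppose that $1<r<1/\rho$ and $N(g_r)\le CQ(g_r)$. Then there is a unit vector $\xi\ge0$ such that the symmetric set $E=\{s:u_\xi(s)>\delta\}$ satisfies
$$g_r(E)\ge\tfrac14Q(g_r)\qquad\text{and}\qquad\sup_{x\in G}g_r(xE)\le\delta^{-2}Q(g_r).$$
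\end{prop}

\begin{proof}
By \eqref{eq-finite} and \eqref{eq-diag}, we can choose $\xi$ with $\la g_r,u_\xi^2\ra\ge Q(g_r)/2$. The function $u_\xi$ is symmetric, so $E=E^{-1}$. Since $0\le u_\xi\le1$,
$$u_\xi^2=(u_\xi-\delta)_+^2+2\int_0^\delta(u_\xi-t)_+\,dt\le1_E+2\int_0^\delta(u_\xi-t)_+\,dt .$$
Lemma \ref{L:level} and \eqref{eq-delta} now give
$$\tfrac12Q(g_r)\le g_r(E)+2N(g_r)\int_0^\delta\log(1/t)\,dt\le g_r(E)+\tfrac14Q(g_r),$$
which is the first inequality. For the second, note that $s\mapsto u_\xi(x^{-1}s)$ belongs to $\U$ and exceeds $\delta$ on $xE$.
\end{proof}

\subsection{Almost orthogonal translates}\label{S:orth}

The next lemma is the main step. It compares a convolution of two pieces of the Green function with the Green function itself, by counting the ways in which a path can be cut in two.

\begin{lem}\label{L:paths}
Let $1<r<1/\rho$ and $g=g_r$. Let $E\subseteq G$ satisfy $g(E)>0$ and $m:=\sup_xg(xE)<\infty$. Define
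$$\beta=\frac{g1_E}{g(E)},\qquad h(z)=\sum_{s\in G}\beta(s)\,g(z^{-1}s^{-1}E)\quad(z\in G).$$
Then for every integer $\ell\ge1$ we have
\begin{equation}\label{eq-average}
\la\mu^{*\ell},h\ra\le r^{-\ell}m
\end{equation}
and
\begin{equation}\label{eq-junction}
\norm{\lambda(\beta)\lambda(z)\lambda(\beta)}^2\le\frac{2Q(g)}{g(E)^2}\big(h(z)+\ell\kappa^{-\ell}\big)\qquad(z\in S^\ell).
\end{equation}
\end{lem}

\begin{proof}
For each $s\in G$, inequality \eqref{eq-super} gives
$$\sum_z\mu^{*\ell}(z)\,g(z^{-1}s^{-1}E)=(\mu^{*\ell}*g)(s^{-1}E)\le r^{-\ell}m .$$
Averaging with respect to $\beta$ proves \eqref{eq-average}.

To prove \eqref{eq-junction}, let $W$ be the set of all finite words in the alphabet $S$, including the empty word. No cancellation is performed in words. For $\gamma=(s_1,\dots,s_k)\in W$, put
$$\bar\gamma=s_1\cdots s_k\in G,\qquad p(\gamma)=r^k\mu(s_1)\cdots\mu(s_k).$$
Both maps are multiplicative under concatenation, and
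\begin{equation}\label{eq-words}
g(x)=\sum_{\gamma\in W,\ \bar\gamma=x}p(\gamma)\qquad(x\in G).
\end{equation}
Fix a word $w$ of length $\ell$ with $\bar w=z$. Since $r>1$, we have $p(w)\ge\kappa^\ell$.

By a {\it cut} of $\gamma\in W$ we mean a factorization $\gamma=\alpha w\alpha'$ in $W$ with $\bar\alpha\in E$ and $\bar\alpha'\in E$. A cut is determined by its {\it position}, which is the length of $\alpha$. Let $c(\gamma)$ be the number of cuts of $\gamma$. For every function $v\ge0$ on $G$, it follows from \eqref{eq-words} that
\begin{equation}\label{eq-first}
\sum_{\gamma\in W}p(\gamma)c(\gamma)v(\bar\gamma)=p(w)\,g(E)^2\sum_{s,t\in G}\beta(s)\beta(t)v(szt).
\end{equation}
We now estimate $\sum_\gamma p(\gamma)c(\gamma)^2$. The number $c(\gamma)^2$ counts ordered pairs of cuts of $\gamma$, say at positions $i$ and $j$. There are two cases.

{\it Case I:} $|i-j|<\ell$. The word $\gamma$ has at most $2\ell\,c(\gamma)$ such pairs. By \eqref{eq-first} with $v=1$, their total contribution is at most
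$$2\ell\,p(w)\,g(E)^2 .$$

{\it Case II:} $|i-j|\ge\ell$. By symmetry, it is enough to count the pairs with $j\ge i+\ell$ and double the result. The two copies of $w$ do not overlap, so that
$$\gamma=\alpha\,w\,\zeta\,w\,\alpha',$$
and the triple of words $(\alpha,\zeta,\alpha')$ determines $(\gamma,i,j)$. The first cut gives $\bar\alpha\in E$. The second gives $\bar\alpha z\bar\zeta\in E$ and $\bar\alpha'\in E$. Keeping only these three conditions and using \eqref{eq-words}, we find that the total contribution is at most
$$2p(w)^2\sum_{s\in E}g(s)\,g(z^{-1}s^{-1}E)\,g(E)=2p(w)^2g(E)^2h(z).$$

The two cases together yield
\begin{equation}\label{eq-second}
\sum_{\gamma\in W}p(\gamma)c(\gamma)^2\le2p(w)^2g(E)^2\big(h(z)+\ell\kappa^{-\ell}\big).
\end{equation}
Now let $u\in\U$. By \eqref{eq-words}, we have $\sum_\gamma p(\gamma)u(\bar\gamma)^2=\la g,u^2\ra\le Q(g)$. We take $v=u$ in \eqref{eq-first}, apply the Cauchy--Schwarz inequality to the left side, and use \eqref{eq-second}. This gives
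$$p(w)^2g(E)^4\Big(\sum_{s,t}\beta(s)\beta(t)u(szt)\Big)^2\le2p(w)^2g(E)^2\big(h(z)+\ell\kappa^{-\ell}\big)\,Q(g).$$
Taking the supremum over $u\in\U$ and using \eqref{eq-norm}, we obtain \eqref{eq-junction}.
\end{proof}

We next show how almost orthogonality separates $N$ from $Q$.

\begin{lem}\label{L:matrix}
Let $\beta$ be a symmetric probability measure on $G$, and let $a_1,\dots,a_n\in G$ satisfy
\begin{equation}\label{eq-orth}
\norm{\lambda(\beta)\lambda(a_i^{-1}a_j)\lambda(\beta)}\le n^{-4}\qquad(i\ne j).
\end{equation}
Then the function $\nu(x)=\sum_{i,j=1}^n\beta(a_i^{-1}xa_j)$ satisfies
$$N(\nu)\ge nN(\beta)\qquad\text{and}\qquad Q(\nu)\le2 .$$
\end{lem}

\begin{proof}
Let $F\subseteq G$ be finite and non-empty, and let $F'=\bigcup_ia_iF$. Then $|F'|\le n|F|$, and
$$\sum_{x,y\in F'}\nu(xy^{-1})\ge\sum_{i,j}\ \sum_{x\in a_iF,\ y\in a_jF}\beta(a_i^{-1}xy^{-1}a_j)=n^2\sum_{x,y\in F}\beta(xy^{-1}).$$
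This proves the first inequality.

For the second, fix $u=u_{\xi,\eta}\in\U$ and put
$$q=\la\nu,u^2\ra=\sum_{i,j}\sum_s\beta(s)\,u(a_isa_j^{-1})^2\le n^2 .$$
Let $\beta_{ij}(s)=\beta(s)u(a_isa_j^{-1})$. As $\beta$ is a probability measure, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq-mass}
\sum_{i,j}\norm{\beta_{ij}}_1^2\le q .
\end{equation}
Consider the operators
$$T_i=\sum_j\lambda(\beta_{ij})\lambda(a_j^{-1}),\qquad T=\sum_i\lambda(a_i)T_i .$$
Then $q=\la T\xi,\eta\ra\le\norm{T}$.

Each of the functions $s\mapsto\beta_{ij}(s)$ and $s\mapsto\beta_{ij}(s^{-1})$ lies between $0$ and $\beta$. By \eqref{eq-norm}, the bound \eqref{eq-orth} therefore remains valid when each factor $\lambda(\beta)$ is replaced by any $\lambda(\beta_{kl})$ or $\lambda(\beta_{kl})^*$. Expanding
$$T_iT_i^*=\sum_{j,j'}\lambda(\beta_{ij})\lambda(a_j^{-1}a_{j'})\lambda(\beta_{ij'})^*,$$
we get
$$\norm{T_i}^2\le\sum_j\norm{\beta_{ij}}_1^2+n^{-2}.$$
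Similarly, for $i\ne i'$,
$$\norm{T_i^*\lambda(a_i^{-1}a_{i'})T_{i'}}\le\sum_{j,j'}\norm{\lambda(\beta_{ij})^*\lambda(a_i^{-1}a_{i'})\lambda(\beta_{i'j'})}\le n^{-2}.$$
Since $T^*T=\sum_{i,i'}T_i^*\lambda(a_i^{-1}a_{i'})T_{i'}$, these estimates and \eqref{eq-mass} give
$$q^2\le\norm{T^*T}\le\sum_{i,j}\norm{\beta_{ij}}_1^2+1\le q+1 .$$
Hence $q\le2$.
\end{proof}

\subsection{The characterization of amenability}\label{S:main}

We can now put the pieces together.

\begin{thm}\label{T:ratio}
Let $G$ be a non-amenable discrete group, and let $C>0$. Then there is a finitely supported function $\nu:G\to[0,\infty)$ with $N(\nu)>CQ(\nu)$.
\end{thm}

\begin{proof}
It suffices to find any $\nu\ge0$ with $N(\nu)>CQ(\nu)$, because then $N(\nu1_F)>CQ(\nu)\ge CQ(\nu1_F)$ for some finite set $F$. If one of the functions $g_r$ has this property, there is nothing more to prove. So we assume that
\begin{equation}\label{eq-assume}
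N(g_r)\le CQ(g_r)\qquad(1<r<1/\rho).
\end{equation}

We choose the parameters in the following order. First take $\delta\in(0,1)$ satisfying \eqref{eq-delta}, and then an integer $n\ge2$ with $n\delta^2>4C$. Next take $\ell\ge1$ such that
\begin{equation}\label{eq-ell}
32\,n^2\delta^{-2}\rho^{\ell/2}\le\tfrac12n^{-8}.
\end{equation}
By Proposition \ref{P:blowup} and \eqref{eq-assume}, we have $Q(g_r)\to\infty$ as $r\to1/\rho$. Thus we can finally take $r\in(\rho^{-1/2},\rho^{-1})$ such that $g=g_r$ satisfies
\begin{equation}\label{eq-r}
\frac{32\,\ell\kappa^{-\ell}}{Q(g)}\le\tfrac12n^{-8}.
\end{equation}

Let $\xi$ and $E$ be given by Proposition \ref{P:set}, and let $\beta$ and $h$ be as in Lemma \ref{L:paths}. Then $\beta$ is a symmetric probability measure, and $u_\xi>\delta$ on its support. By Lemma \ref{L:level}(i),
\begin{equation}\label{eq-Nbeta}
N(\beta)\ge\delta^2/2 .
\end{equation}

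Let $a_1,\dots,a_n$ be independent random elements of $G$ with law $\sigma^{*\ell}$. Since $\sigma$ is symmetric, $a_i^{-1}a_j$ has law $\mu^{*\ell}$ whenever $i\ne j$. By \eqref{eq-average} and Proposition \ref{P:set}, the expectation of $\sum_{i\ne j}h(a_i^{-1}a_j)$ is at most $n^2r^{-\ell}\delta^{-2}Q(g)$. As $r^{-\ell}\le\rho^{\ell/2}$, we can therefore fix $a_1,\dots,a_n$ such that
$$a_i^{-1}a_j\in S^\ell\quad\text{and}\quad h(a_i^{-1}a_j)\le n^2\delta^{-2}\rho^{\ell/2}Q(g)\qquad(i\ne j).$$
Using \eqref{eq-junction}, the bound $g(E)\ge Q(g)/4$, and then \eqref{eq-ell} and \eqref{eq-r}, we obtain for $i\ne j$
$$\norm{\lambda(\beta)\lambda(a_i^{-1}a_j)\lambda(\beta)}^2\le\frac{32}{Q(g)}\Big(n^2\delta^{-2}\rho^{\ell/2}Q(g)+\ell\kappa^{-\ell}\Big)\le n^{-8}.$$
Thus Lemma \ref{L:matrix} applies. By \eqref{eq-Nbeta}, the function $\nu$ defined there satisfies
$$N(\nu)\ge n\delta^2/2>2C\ge CQ(\nu),$$
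as required.
\end{proof}

\begin{thm}\label{T:function}
Let $G$ be a non-amenable discrete group. Then there is a countably supported function $\varphi:G\to[0,\infty)$ with the following properties:
\begin{enumerate}
\item[(i)] $Q(\varphi^2)\le1$, but $\varphi$ is not a Littlewood function;
\item[(ii)] every $\psi$ with $|\psi|\le\varphi$ satisfies $\norm{\psi}_M\le1$ and is a limit in $MA(G)$ of finitely supported functions;
\item[(iii)] $\eps\varphi\notin\Mcb(G)$ for almost every choice of signs $\eps$.
\end{enumerate}
\end{thm}

\begin{proof}
By Theorem \ref{T:ratio} and homogeneity, there are finitely supported $\nu_k\ge0$ with $Q(\nu_k)\le4^{-k}$ and $N(\nu_k)\ge k$ for all $k\ge1$. Put
$$\varphi=\Big(\sum_{k\ge1}\nu_k\Big)^{1/2}.$$
The series converges pointwise, because $\U$ contains the indicator function of every point. We have $Q(\varphi^2)\le1$ and $N(\varphi^2)=\infty$, so (i) follows from Theorem \ref{T:Pisier}.

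Let $|\psi|\le\varphi$, and let $F_k$ be the union of the supports of $\nu_1,\dots,\nu_k$. Then $|\psi-\psi1_{F_k}|^2\le\sum_{j>k}\nu_j$. Lemma \ref{L:Q} gives $\norm{\psi}_M\le1$ and $\norm{\psi-\psi1_{F_k}}_M\le2^{-k}$, which proves (ii).

Finally, the set $\{\eps:\eps\varphi\in\Mcb(G)\}$ is a countable union of closed sets, depends on countably many coordinates, and is invariant under changing finitely many signs. By Kolmogorov's zero-one law, its probability is $0$ or $1$. The value $1$ is excluded by (i) and Theorem \ref{T:Pisier}.
\end{proof}

\begin{thm}\label{T:main}
For a discrete group $G$, the following are equivalent:
\begin{enumerate}
\item[(i)] $G$ is amenable;
\item[(ii)] $MA(G)=\Mcb(G)$;
\item[(iii)] the norms $\norm{\cdot}_M$ and $\norm{\cdot}_{cb}$ are equivalent on the finitely supported functions;
\item[(iv)] every function $\varphi$ with $\varphi A(G)\subseteq\ell^2(G)$ is a Littlewood function.
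\end{enumerate}
\end{thm}

\begin{proof}
The implication (i)$\Rightarrow$(ii) is the classical fact that $MA(G)=B(G)$ for amenable $G$ (see \cite{DH}), and (ii)$\Rightarrow$(iii) follows from the open mapping theorem.

Assume (iii), say $\norm{\psi}_{cb}\le K\norm{\psi}_M$ for finitely supported $\psi$, and let $\varphi A(G)\subseteq\ell^2(G)$. For a bounded function $\eps$ and a finite set $F$, Lemma \ref{L:Q} gives
$$\norm{\eps\varphi1_F}_{cb}\le K\norm{\eps}_\infty Q(|\varphi|^2)^{1/2}<\infty .$$
Passing to the pointwise limit along the finite subsets of $G$, we get $\eps\varphi\in\Mcb(G)$. By Theorem \ref{T:Pisier}, $\varphi$ is a Littlewood function. This proves (iv).

Lastly, (iv)$\Rightarrow$(i) follows from Theorem \ref{T:function}(i) and Lemma \ref{L:Q}.
\end{proof}

\begin{rem}
By Losert's theorem on $SL(2,\mathbb{R})$ \cite{Lo2}, the implication (ii)$\Rightarrow$(i) does not extend to all locally compact groups.
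\end{rem}

\section{Remarks on compact multipliers and Khintchine inequalities}\label{S:remarks}

Let $A_M(G)$ and $A_{cb}(G)$ be the closures of $A(G)$ in $MA(G)$ and in $\Mcb(G)$, respectively. The failure of complete boundedness already occurs in $A_M(G)$.

\begin{cor}\label{C:compact}
Let $G$ be a non-amenable discrete group. Then there is a non-negative function $\psi\in A_M(G)$, with $\psi A(G)\subseteq\ell^2(G)$, such that $\lambda(s)\mapsto\psi(s)\lambda(s)$ defines a compact operator on $C_r^*(G)$ which is not completely bounded. Consequently, a discrete group $G$ is amenable if and only if $A_M(G)=A_{cb}(G)$.
\end{cor}

\begin{proof}
Take $\varphi$ from Theorem \ref{T:function} and signs $\eps$ with $\eps\varphi\notin\Mcb(G)$. At least one of the functions $(\eps\varphi)_+$ and $(-\eps\varphi)_+$ lies outside $\Mcb(G)$; call it $\psi$. Since $0\le\psi\le\varphi$, it multiplies $A(G)$ into $\ell^2(G)$ and is a limit in $MA(G)$ of finitely supported functions. These act on $C_r^*(G)$ as finite rank operators, so $\psi$ acts compactly. For the last statement, note that the two norms are equivalent when $G$ is amenable.
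\end{proof}

It is shown in \cite[Corollary 3.11]{HTT} that compact multipliers on an amenable discrete group are automatically completely compact. By Corollary \ref{C:compact}, on every other discrete group a compact element of $MA(G)$ need not even be completely bounded.

Our result can also be read as a statement about Khintchine inequalities. By duality, the condition $Q(\varphi^2)\le1$ says that
$$\Big\Vert\sum_s\varphi(s)a_s\lambda(s)\Big\Vert\le\Big(\sum_s|a_s|^2\Big)^{1/2}$$
for all finitely supported families of scalars. By \cite[Theorem 0.1(v)]{Pi}, $\varphi$ is a Littlewood function exactly when there is a constant $K$ such that
$$\Big\Vert\sum_s\varphi(s)\lambda(s)\otimes a_s\Big\Vert\le K\max\Big\{\Big\Vert\sum_sa_s^*a_s\Big\Vert^{1/2},\ \Big\Vert\sum_sa_sa_s^*\Big\Vert^{1/2}\Big\}$$
for all finitely supported families of Hilbert space operators. Thus Theorem \ref{T:main} shows that the scalar inequality implies its operator-valued version for every $\varphi$ if and only if $G$ is amenable.

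\section{Examples}\label{S:examples}

\subsection{Groups without free subgroups}

Bo\.zejko's theorem does not apply to the free Burnside groups $B(m,n)$ with $m\ge2$ and odd $n\ge665$, which are non-amenable by \cite{Ad}. Nor does it apply to Olshanskii's non-amenable groups with only cyclic proper subgroups \cite{Ol}, or to Monod's non-amenable groups of piecewise projective homeomorphisms of the line \cite{Mo}. By Theorem \ref{T:main}, each of these groups satisfies $MA(G)\ne\Mcb(G)$.

\subsection{The free group $\Fb_2$}

Here the conclusion is known, but it illustrates the first alternative in the proof of Theorem \ref{T:ratio}. Let $\sigma$ be uniform on the two generators and their inverses, and let $|x|$ be the word length. Then $\rho=3/4$, and the formula for the Green function of a homogeneous tree \cite[Lemma 1.24]{Wo} gives
$$g_r(x)\le3\cdot3^{-|x|/2}\qquad(1<r<4/3).$$
Haagerup's inequality \cite{Ha} says, in dual form, that $\sum_{|x|=k}u(x)^2\le(k+1)^2$ for $u\in\U$. Hence the reciprocal $\varphi(x)=3^{-|x|/4}$ of an exponential weight satisfies
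$$Q(\varphi^2)\le\sum_{k\ge0}(k+1)^23^{-k/2}<\infty .$$
On the other hand, $N(\varphi^2)\ge\frac13\sup_rN(g_r)=\infty$ by Proposition \ref{P:blowup}. As in the proof of Theorem \ref{T:function}, it follows that $\pm3^{-|x|/4}$ belongs to $MA(\Fb_2)\setminus\Mcb(\Fb_2)$ for almost every choice of signs.

\subsection{Green functions concentrating on an amenable subgroup}

We close with the situation that motivates the second alternative; it is not used in the proofs. If $H$ is an amenable subgroup of $G$, then taking $\xi$ to be normalized indicator functions of F\o lner sets of $H$ shows that $Q(g_r)\ge g_r(H)$. For certain random walks on free products of abelian groups, the Green function at the radius of convergence has infinite sum over a free factor. These are the spectrally degenerate walks, which originate in the work of Cartwright \cite{Ca}; see also \cite{DPT}. So $Q(g_r)$ need not remain bounded, and Proposition \ref{P:blowup} alone does not prove Theorem \ref{T:ratio}. The set $E$ of Proposition \ref{P:set} plays the part of the subgroup $H$, and Lemma \ref{L:paths} replaces the free product structure.

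\begin{thebibliography}{99}

\bibitem{Ad} S. I. Adian, {\it Random walks on free periodic groups}, Izv. Akad. Nauk SSSR Ser. Mat. {\bf 46} (1982), 1139--1149.

\bibitem{BL} Y. Bilu and N. Linial, {\it Lifts, discrepancy and nearly optimal spectral gap}, Combinatorica {\bf 26} (2006), 495--519.

\bibitem{Bo1} M. Bo\.zejko, {\it Remark on Herz--Schur multipliers on free groups}, Math. Ann. {\bf 258} (1981), 11--15.

\bibitem{Bo2} M. Bo\.zejko, {\it Positive definite bounded matrices and a characterization of amenable groups}, Proc. Amer. Math. Soc. {\bf 95} (1985), 357--360.

\bibitem{BF} M. Bo\.zejko and G. Fendler, {\it Herz--Schur multipliers and completely bounded multipliers of the Fourier algebra of a locally compact group}, Boll. Un. Mat. Ital. A (6) {\bf 3} (1984), 297--302.

\bibitem{BFZ} M. Brannan, B. Forrest and C. Zwarich, {\it Leinert sets and complemented ideals in Fourier algebras}, arXiv:1602.04778.

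\bibitem{Ca} D. I. Cartwright, {\it Some examples of random walks on free products of discrete groups}, Ann. Mat. Pura Appl. {\bf 151} (1988), 1--15.

\bibitem{DH} J. De Canni\`ere and U. Haagerup, {\it Multipliers of the Fourier algebras of some simple Lie groups and their discrete subgroups}, Amer. J. Math. {\bf 107} (1985), 455--500.

\bibitem{DPT} M. Dussaule, M. Peign\'e and S. Tapie, {\it Exotic local limit theorems at the phase transition in free products}, arXiv:2303.05818.

\bibitem{GGMT} M. Gerasimova, D. Gruber, N. Monod and A. Thom, {\it Asymptotics of Cheeger constants and unitarisability of groups}, J. Funct. Anal. {\bf 278} (2020), 108457.

\bibitem{Ha} U. Haagerup, {\it An example of a non nuclear $C^*$-algebra, which has the metric approximation property}, Invent. Math. {\bf 50} (1979), 279--293.

\bibitem{HSS} U. Haagerup, T. Steenstrup and R. Szwarc, {\it Schur multipliers and spherical functions on homogeneous trees}, Internat. J. Math. {\bf 21} (2010), 1337--1382.

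\bibitem{HTT} W. He, I. G. Todorov and L. Turowska, {\it Completely compact Herz--Schur multipliers of dynamical systems}, arXiv:2107.03386.

\bibitem{Ke} H. Kesten, {\it Full Banach mean values on countable groups}, Math. Scand. {\bf 7} (1959), 146--156.

\bibitem{LSS} H. H. Lee, E. Samei and N. Spronk, {\it Some weighted group algebras are operator algebras}, Proc. Edinb. Math. Soc. {\bf 58} (2015), 499--519.

\bibitem{Lo1} V. Losert, {\it Properties of the Fourier algebra that are equivalent to amenability}, Proc. Amer. Math. Soc. {\bf 92} (1984), 347--354.

\bibitem{Lo2} V. Losert, {\it On multipliers and completely bounded multipliers -- the case $SL(2,\mathbb{R})$}, arXiv:1912.00720.

\bibitem{Mo} N. Monod, {\it Groups of piecewise projective homeomorphisms}, Proc. Natl. Acad. Sci. USA {\bf 110} (2013), 4524--4527.

\bibitem{Ne} C. Nebbia, {\it Multipliers and asymptotic behaviour of the Fourier algebra of nonamenable groups}, Proc. Amer. Math. Soc. {\bf 84} (1982), 549--554.

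\bibitem{Ol} A. Yu. Olshanskii, {\it On the question of the existence of an invariant mean on a group}, Uspekhi Mat. Nauk {\bf 35} (1980), no. 4, 199--200.

\bibitem{OA} OpenAI, {\it Unitarizability implies amenability for discrete groups}, preprint, September 2026, github.com/openai/math.

\bibitem{Pi} G. Pisier, {\it Multipliers and lacunary sets in non-amenable groups}, Amer. J. Math. {\bf 117} (1995), 337--376; arXiv:math/9212207.

\bibitem{Va} N. Th. Varopoulos, {\it On an inequality of von Neumann and an application of the metric theory of tensor products to operators theory}, J. Funct. Anal. {\bf 16} (1974), 83--100.

\bibitem{Wo} W. Woess, {\it Random walks on infinite graphs and groups}, Cambridge Tracts in Mathematics 138, Cambridge University Press, 2000.

\bibitem{Wy} J. Wysocza\'nski, {\it Characterization of amenable groups and the Littlewood functions on free groups}, Colloq. Math. {\bf 55} (1988), 261--265.

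\end{thebibliography}

\end{document}
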